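\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\ex}{ex}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\title[Wigner's expansion of the electron gas]{Stationary Langevin diffusions and Wigner's\\ low density expansion of the electron gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

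\begin{document}

\begin{abstract}
Wigner predicted in 1938 that the ground state energy per particle of the infinite electron gas behaves at low density like $e_{\rm cl}\,r_s^{-1}+b\,r_s^{-3/2}$, the second term being the zero-point energy of a crystal. We prove this expansion, with an error $o(r_s^{-3/2})$, without assuming crystallization. The coefficient $b$ is the least harmonic zero-point energy per particle among classical near minimizers, and $\sqrt3/2\le b\le 3/2$. It takes the predicted numerical value if the classical gas crystallizes on the body-centered cubic lattice, a conjecture that we do not settle. For the Coulomb gas in dimensions $8$ and $24$ we identify the coefficient unconditionally. The main step is a lower bound that is uniform in the number of particles. It is obtained by running the stationary Langevin diffusion of the squared wave function for a short time and comparing the path with its barycenter.
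\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge3$ and let $g(z)=|z|^{2-d}/(d-2)$ be the Coulomb potential. Write $B_r$ for the open ball of radius $r$ about the origin of $\R^d$, and set $\rho_0=1/|B_1|$. \textbf{Jellium} consists of $N$ point charges in the ball of radius $R=N^{1/d}$, together with a neutralizing background of density $\rho_0$. Its potential energy is
\begin{equation}\label{eq:jellium}
V(x)=\sum_{i<j}g(x_i-x_j)-\rho_0\sum_i\int_{B_R}g(x_i-z)\,dz+\frac{\rho_0^2}{2}\iint_{B_R^2}g(z-z')\,dz\,dz'.
\end{equation}
Let $E_N(0)$ be the minimum of $V$ over $\overline{B}_R^{\,N}$. For $\hbar>0$, let $E_N(\hbar)$ be the infimum of
\[
\cE_\hbar(\psi)=\int\Big(\frac{\hbar^2}{2}|\nabla\psi|^2+V|\psi|^2\Big)
\]
over normalized fermionic wave functions in $H^1_0(B_R^N)$. The number of spin states is arbitrary, and squared norms include the sum over spins. Our proofs apply to bosons as well.

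The case $d=3$ is the electron gas. By scaling, its ground state energy per electron at Wigner--Seitz radius $r_s$ is, in Hartree units,
\[
e(r_s)=\frac1{r_s}\lim_{N\to\infty}\frac{E_N(r_s^{-1/2})}{N}.
\]
This limit and its classical counterpart $e_{\rm cl}=\lim_N E_N(0)/N$ exist by the work of Lieb and Narnhofer \cite{LN75}. Wigner \cite{Wig38} argued that for large $r_s$ the electrons vibrate about the sites of a lattice, and hence that
\begin{equation}\label{eq:wigner}
e(r_s)=\frac{e_{\rm cl}}{r_s}+\frac{b}{r_s^{3/2}}+o\big(r_s^{-3/2}\big),\qquad r_s\to\infty .
\end{equation}
Treating the electrons as independent oscillators, he found $b=3/2$. Summing over the phonons of the body-centered cubic (bcc) lattice gives $b\approx1.33$ \cite{CM60,Car61}. The form \eqref{eq:wigner} is built into standard parametrizations of the local density approximation, such as \cite{PW92}. Can it be derived from the Hamiltonian?

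The difficulty is the order of the limits. For fixed $N$, the harmonic approximation works because the wave function concentrates near the minimizers of $V$ as $\hbar\to0$. In \eqref{eq:wigner} the number of particles goes to infinity first, so the wave function spreads over configurations whose energy exceeds the minimum by an amount proportional to $N$. These configurations may contain defects, and it is not known that they resemble a lattice. Even for a lattice the Hessian has no spectral gap, and its entries are not absolutely summable.

We prove \eqref{eq:wigner} in Theorem \ref{thm:main} and Corollary \ref{cor:3d}. The coefficient is
\[
b=\inf\ \liminf_{N\to\infty}\ \frac1{2N}\Tr\sqrt{\big(\nabla^2V(y^N)\big)_+},
\]
where the infimum runs over sequences of well separated configurations with $V(y^N)=E_N(0)+o(N)$. It satisfies $\sqrt3/2\le b\le3/2$. Its exact value is thereby reduced to a question about the classical gas. Theorem \ref{thm:lattice} shows that $b$ is the bcc phonon sum if classical near minimizers are locally bcc. That hypothesis is a form of the crystallization conjecture \cite{BL15}, and we do not prove it. In dimensions $8$ and $24$ the corresponding hypothesis can be verified, and Theorem \ref{thm:e8} gives the coefficient with no assumption.

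The lower bound is based on an idea from the work of Agarwal, Harchaoui, Mulcahy and Pal \cite{AHMP24} on Schr\"odinger bridges with equal marginals. Given a density $\rho$, they run the Langevin diffusion
\begin{equation}\label{eq:langevin}
dX_t=\tfrac12\nabla\log\rho(X_t)\,dt+dM_t,\qquad X_0\sim\rho,
\end{equation}
for a short time $\eps$, where $M$ is a standard Brownian motion. Three features make it useful. Its law at every time is exactly $\rho$. Its entropy relative to Brownian motion is $\eps/8$ times the Fisher information of $\rho$. Finally, taking a barycenter has the effect of a step along the score $\nabla\log\rho$, without the score appearing in the formula.

We apply this in $\R^{dN}$ with $\rho=|\psi|^2$, and take the barycenter in time, $\bar X=\eps^{-1}\int_0^\eps X_t\,dt$. Whatever the configuration $\bar X$ may be, its energy is at least $E_N(0)$. Stationarity therefore gives, informally,
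\begin{equation}\label{eq:heuristic}
\E_\rho V-E_N(0)\ \ge\ \E\,\frac1\eps\int_0^\eps\big(V(X_t)-V(\bar X)\big)dt
\ \approx\ \E\,\frac1{2\eps}\int_0^\eps (X_t-\bar X)\cdot\nabla^2V(X_0)(X_t-\bar X)\,dt .
\end{equation}
The linear term of the Taylor expansion cancels exactly, so we never have to locate a minimizer of $V$. The kinetic energy dominates $\hbar^2/\eps$ times the relative entropy of the path. Adding it to \eqref{eq:heuristic} leaves a Gaussian variational problem, whose value approaches $\frac\hbar2\Tr\sqrt{\nabla^2V}$ when $\eps/\hbar$ is large. Reversibility gives each particle Gaussian displacement bounds that do not depend on $\rho$ or on $N$, and this controls the error in \eqref{eq:heuristic}.

Section \ref{sec:langevin} makes this argument precise for a smooth interaction. Section \ref{sec:classical} shows that the Coulomb singularity and the negative eigenvalues of the Hessian do no harm. Section \ref{sec:expansion} proves the expansion, and Section \ref{sec:examples} evaluates $b$ for crystals.

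\textbf{Discussion of earlier work.}
At high density the first two terms of the jellium energy are known rigorously \cite{GS94}. At low density, Lewin, Lieb and Seiringer \cite{LLS18} obtained the leading term for the closely related uniform electron gas; see also their review \cite{LLS19}. Wigner's independent oscillators give an upper bound of order $r_s^{-3/2}$ for the correction. We know of no earlier lower bound of that order, and no earlier proof that the coefficient exists. In one dimension the energy is exactly quadratic once the particles are ordered, and much more is known \cite{BL75}.

For fixed $N$ the harmonic approximation is classical \cite{Sim83}. With a prescribed one-particle density and fixed $N$, Lewin \cite{Lew18} proved an upper bound of order $\hbar$. In that setting Colombo, Di Marino and Stra \cite{CDS21} proved a zero-point lower bound that allows degenerate minima, and a matching upper bound for two electrons on a line. These results are not uniform in $N$. Expansions that are uniform in the dimension were obtained by Helffer and Sj\"ostrand \cite{HS92} for a single, uniformly nondegenerate well, a hypothesis that excludes jellium.

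Besides the mechanism of \cite{AHMP24}, we use several older ideas. The link between Fisher information and entropy per unit time goes back to Donsker and Varadhan \cite{DV75}. Expanding a potential about the time average of a path is Feynman's centroid method \cite{FH65}. The displacement bounds come from the decomposition of Lyons and Zheng \cite{LZ88}. Lemma \ref{lem:separation} adapts a separation argument of Lieb; see \cite{LRY19}.

\section{A Lower Bound on the Energy by Langevin Diffusion}\label{sec:langevin}

\subsection{Preliminaries}
For $u=(u_1,\dots,u_N)\in(\R^d)^N$ put $|u|_p=(\sum_i|u_i|^p)^{1/p}$. Constants $C$ depend only on $d$ and on the smoothing function fixed in Section \ref{sec:classical}. Any further dependence is shown by subscripts, and no constant depends on $N$ or $\hbar$. For a symmetric matrix $A=A_+-A_-$, split into its positive and negative parts, define the \textbf{zero-point energy}
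\[
\cZ(A)=\tfrac12\Tr\sqrt{A_+}.
\]
The Hoffman--Wielandt inequality says that the ordered eigenvalues of two symmetric matrices differ in $\ell^2$ by at most the Hilbert--Schmidt distance. With H\"older's inequality it gives, for matrices of size $n$,
\begin{equation}\label{eq:HW}
|\cZ(A)-\cZ(A')|\le \tfrac12n^{3/4}\|A-A'\|_{HS}^{1/2},\qquad |\Tr A_--\Tr A'_-|\le n^{1/2}\|A-A'\|_{HS}.
\end{equation}
The Fisher information of a density is $I(\rho)=\E_\rho|\nabla\log\rho|^2=4\int|\nabla\sqrt\rho|^2$.

\begin{assumption}\label{ass:rho}
The density $\rho$ on $\R^{dN}$ is the convolution of a compactly supported probability measure with a Gaussian $\mathcal N(0,\tau\Id)$, for some $\tau>0$.
\end{assumption}

None of our estimates depends on $\tau$. The assumption makes $\nabla\log\rho$ smooth and globally Lipschitz, so \eqref{eq:langevin} has a unique solution, which is stationary and reversible. Let $\mathcal Q_x$ be its law on $[0,\eps]$ given $X_0=x$, and let $\mathcal W_x$ be Wiener measure started at $x$. By Girsanov's theorem and stationarity, as in the proof of \cite[Theorem 1]{AHMP24}, the relative entropy satisfies
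\begin{equation}\label{eq:entropy}
\int\KL(\mathcal Q_x\,|\,\mathcal W_x)\,\rho(x)\,dx=\frac\eps8\,I(\rho).
\end{equation}

Write $\langle f\rangle=\eps^{-1}\int_0^\eps f_t\,dt$ for time averages, and set
\[
\bar X=\langle X\rangle,\qquad U_t=X_t-\bar X,\qquad m_i=\sup_{t\le\eps}|X_{i,t}-X_{i,0}|.
\]
Then $|U_{i,t}|\le2m_i$. We also use the integrable weight $\kappa(z)=(1+|z|)^{-d-1}$ and the random variables
\[
\kappa^*_{ij}=\sup\big\{\kappa(z):\ |z-(X_{i,0}-X_{j,0})|\le m_i+m_j\big\}.
\]

\subsection{Comparison of the Path with its Barycenter}
The first lemma lets us treat the displacements as if they were Gaussian and independent of the starting configuration.

\begin{lemma}\label{lem:pair}
Under Assumption \ref{ass:rho}, for $\eps\le1$, $p\in\{3,4\}$ and all indices $i,j$, possibly equal,
\[
\E\big[\kappa^*_{ij}(m_i+m_j)^p\big]\le C\eps^{p/2}\,\E_\rho\,\kappa(x_i-x_j).
\]
\end{lemma}

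\begin{proof}
The Brownian motion $M$ is independent of $X_0$. By reversibility,
\[
\hat M_t=X_{\eps-t}-X_\eps-\frac12\int_0^t\nabla\log\rho(X_{\eps-s})\,ds,\qquad 0\le t\le\eps,
\]
is a Brownian motion independent of $X_\eps$. The drifts cancel in the identity
\[
2(X_t-X_0)=M_t-(\hat M_\eps-\hat M_{\eps-t}).
\]
Put $M^*=\sup_t|M_{i,t}|+\sup_t|M_{j,t}|$, and define $\hat M^*$ in the same way. Then $m:=m_i+m_j\le2\max(M^*,\hat M^*)$.

Let $z_t=X_{i,t}-X_{j,t}$. Since $\kappa(z+h)\le(1+|h|)^{d+1}\kappa(z)$, we have $\kappa^*_{ij}\le(1+2m)^{d+1}\kappa(z_t)$ both for $t=0$ and for $t=\eps$. Use $t=0$ when $M^*\ge\hat M^*$, and $t=\eps$ otherwise. This gives
\[
\kappa_{ij}^*m^p\le \kappa(z_0)(1+4M^*)^{d+1}(2M^*)^p+\kappa(z_\eps)(1+4\hat M^*)^{d+1}(2\hat M^*)^p .
\]
In each term the factor $\kappa$ is independent of the rest, and $z_\eps$ has the law of $z_0$. Brownian scaling finishes the proof.
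\end{proof}

\begin{theorem}\label{thm:langevin}
Let $w\in C^3(\R^d)$ be even and bounded, with bounded derivatives and $|\nabla^3w|\le C_0\kappa$. Let $W(x)=\sum_{i<j}w(x_i-x_j)+\frac12|x|_2^2+\mathrm{const}$. Let $\rho$ satisfy Assumption \ref{ass:rho}, let $T\ge1$, and suppose that $\eps:=T\hbar\le1$. Then, for every bounded Borel map $A$ from $\R^{dN}$ to the positive semidefinite matrices of size $dN$,
\begin{align*}
\frac{\hbar^2}8I(\rho)+\E_\rho W-\inf W\ \ge\ &\hbar\Big(1-\frac1{\sqrt T}\Big)\E_\rho\cZ(A)-\frac{\hbar\,dN}{4\sqrt T}
+\frac12\E\big\langle U\cdot(\nabla^2W-A)(X_0)\,U\big\rangle\\
&-CC_0\,\eps^{3/2}\,\E_\rho\sum_{i,j}\kappa(x_i-x_j).
\end{align*}
\end{theorem}

The leading constant cannot be improved. For $w=0$ and $A=\Id$ the last two terms vanish, and for large $T$ the right side is close to $\hbar dN/2$, the ground state energy of the harmonic oscillator.

\begin{proof}[Proof of Theorem \ref{thm:langevin}]
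We first bound the potential energy below by a quadratic functional of the path. We then minimize the sum of a quadratic functional and the entropy.

\noindent\textbf{Step 1.} Fix $i<j$, and put $z_t=X_{i,t}-X_{j,t}$ and $\bar z=\langle z\rangle$. All these points lie in the ball of radius $m_i+m_j$ about $z_0$. On that ball, $\nabla^2w$ differs from $\nabla^2w(z_0)$ by at most $CC_0\kappa^*_{ij}(m_i+m_j)$. Expand $w(z_t)$ about $\bar z$ and use $\langle z-\bar z\rangle=0$ to get
\[
\Big|\langle w(z)\rangle-w(\bar z)-\tfrac12\big\langle(z-\bar z)\cdot\nabla^2w(z_0)(z-\bar z)\big\rangle\Big|\le CC_0\,\kappa^*_{ij}(m_i+m_j)^3 .
\]
For the term $\frac12|x|_2^2$ the same expansion is exact. Stationarity gives $\E\langle W(X)\rangle=\E_\rho W$, and $W(\bar X)\ge\inf W$. Summing over pairs and applying Lemma \ref{lem:pair}, we obtain
\begin{equation}\label{eq:step1}
\E_\rho W-\inf W\ge\tfrac12\E\big\langle U\cdot\nabla^2W(X_0)U\big\rangle-CC_0\eps^{3/2}\,\E_\rho\sum_{i,j}\kappa(x_i-x_j).
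\end{equation}

\noindent\textbf{Step 2.} In the orthonormal cosine basis of $L^2[0,\eps]$, a one-dimensional Brownian motion minus its time average has independent centered Gaussian coefficients, with variances $(\eps/\pi l)^2$ for $l\ge1$. Fix $x$, let $\omega_\alpha^2$ be the eigenvalues of $A(x)$, and put $F=\frac1{2\hbar^2}\int_0^\eps U_t\cdot A(x)U_t\,dt$. Then
\[
-\log\E_{\mathcal W_x}e^{-F}=\frac12\sum_\alpha\sum_{l\ge1}\log\Big(1+\frac{T^2\omega_\alpha^2}{\pi^2l^2}\Big)=\frac12\sum_\alpha\log\frac{\sinh T\omega_\alpha}{T\omega_\alpha}.
\]
By the Gibbs variational principle, this is at most $\KL(\mathcal Q_x|\mathcal W_x)+\E_{\mathcal Q_x}F$. For $s>0$,
\[
\log\frac{\sinh s}{s}\ge s-\log(1+2s)\ge s-\sqrt{2s}\ge\Big(1-\frac1{\sqrt T}\Big)s-\frac{\sqrt T}2 .
\]
Multiply by $\hbar^2/\eps=\hbar/T$, integrate against $\rho$ and use \eqref{eq:entropy}. The result is
\[
\frac{\hbar^2}8I(\rho)+\tfrac12\E\big\langle U\cdot A(X_0)U\big\rangle\ge\hbar\Big(1-\frac1{\sqrt T}\Big)\E_\rho\cZ(A)-\frac{\hbar\,dN}{4\sqrt T}.
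\]
Adding \eqref{eq:step1} proves the theorem.
\end{proof}

\section{Second Order Analysis of Classical Jellium}\label{sec:classical}

To apply Theorem \ref{thm:langevin} we need a smooth $W\le V$ with the same minimum as $V$, and a positive semidefinite approximation to its Hessian. This section provides both.

\subsection{Preliminaries}
By Newton's theorem, there is a constant $c_N$ such that on $\overline B_R^{\,N}$
\begin{equation}\label{eq:trap}
V(x)=\sum_{i<j}g(x_i-x_j)+\tfrac12|x|_2^2-c_N .
\end{equation}
From now on $V$ is defined by \eqref{eq:trap} on all of $\R^{dN}$. The \textbf{excess energy} is $\ex(x)=V(x)-E_N(0)$. Let $\cS_N$ be the set of $y\in\overline B_R^{\,N}$ with $|y_i-y_j|\ge1/2$ for all $i\ne j$. For $y\in\cS_N$, the Hessian $H=H(y)=\nabla^2V(y)$ has the $d\times d$ blocks
\begin{equation}\label{eq:hessian}
H_{ij}=-\nabla^2g(y_i-y_j)\quad(i\ne j),\qquad H_{ii}=\Id+\sum_{j\ne i}\nabla^2g(y_i-y_j).
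\end{equation}
Since $\sum_{j\neq i}|y_i-y_j|^{-d-1}\le C$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\big|V(y+v)-V(y)-\nabla V(y)\cdot v-\tfrac12v\cdot Hv\big|\le C|v|_3^3\qquad\text{if }\max_i|v_i|\le\tfrac18 .
\end{equation}

Fix a smooth, radially nonincreasing probability density $\chi$ that is positive exactly on $B_{1/2}$. For $a>0$ set
\[
\chi_a=a^{-d}\chi(\cdot/a),\qquad\sigma_a=\chi_a*\chi_a,\qquad w_a=g*\sigma_a .
\]
The density $\sigma_a$ is radially nonincreasing and positive exactly on $B_a$. The function $w_a$ is smooth and superharmonic. It equals $g$ outside $B_a$, and is smaller than $g$ inside. Let $W_a\le V$ be given by \eqref{eq:trap} with $w_a$ in place of $g$.

\begin{lemma}\label{lem:separation}
Let $0<a<1$, and fix arbitrary points $x_j\in\R^d$ for $j\ne i$. Every minimizer of $x_i\mapsto W_a(x)$ lies in $\overline B_R$, at distance at least $1$ from the other points. Moreover, $\min_{\R^{dN}}W_a=\min_{\R^{dN}}V=E_N(0)$, this minimum is attained in $\cS_N$, and
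\begin{equation}\label{eq:pairs}
P(x):=\#\{(i,j):\ i\ne j,\ |x_i-x_j|<1/2\}\le C\ex(x).
\end{equation}
\end{lemma}

\begin{proof}
We have to minimize the continuous and coercive function $\Phi(z)=\frac12|z|^2+\sum_{j\ne i}w_a(z-x_j)$.

Let $h=w_a-g*(\rho_01_{B_1})$. This radial function vanishes on $\partial B_1$. For $0<r<1$ its radial derivative is $-(\sigma_a(B_r)-r^d)r^{1-d}$, which is negative because $\sigma_a(B_r)\ge\min\{1,(r/a)^d\}$. So $h>0$ in $B_1$. The function $\Phi-h(\cdot-x_j)$ is superharmonic in $x_j+B_1$, and it equals $\Phi$ on the boundary of that ball. Hence $\Phi$ is larger at every point of $x_j+B_1$ than its minimum on the boundary.

Next, $\tilde\Phi(z)=\sum_{j\ne i}w_a(z-x_j)-Ng(z)$ is superharmonic for $|z|>R$ and tends to zero at infinity. Its mean over $\partial B_R$ is negative, by Newton's theorem. So its minimum over $\{|z|\ge R\}$ is attained on $\partial B_R$. The difference $\Phi-\tilde\Phi=\frac12|z|^2+Ng(z)$ is strictly increasing in $|z|\ge R$. Thus $\Phi$ has no minimizer outside $\overline B_R$.

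It follows that a global minimizer of $W_a$ lies in $\overline B_R^{\,N}$ and has all distances at least $1$. At such a point $W_a=V$, which proves the statement about the minima. Finally, $\ex(x)\ge V(x)-W_{3/4}(x)$, and $g-w_{3/4}$ is bounded below on $B_{1/2}$ by a positive constant. This gives \eqref{eq:pairs}.
\end{proof}

We now put $w=w_{1/2}$ and $W=W_{1/2}$. Theorem \ref{thm:langevin} applies to this choice. On $\cS_N$ we have $W=V$ and $\nabla^2W=H$. For any $x$, write $\nabla^2W(x)=K(x)+D(x)$, where $D$ is block diagonal and
\[
K_{ij}(x)=-\nabla^2w(x_i-x_j)\ \text{ for all }i,j,\qquad D_i(x)=F_x(x_i),\qquad F_x(z)=\Id+\sum_j\nabla^2w(z-x_j).
\]
For a set $S$ of indices, $H^S$ denotes $H$ with the block rows and columns outside $S$ set to zero.

Partition $\R^d$ into a grid of cubes $Q$ of diameter $1/4$. Let $n_i=n_i(x)\ge1$ be the number of points of $x$ in the cube containing $x_i$. Since $\kappa$ is summable over the grid,
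\begin{equation}\label{eq:counts}
n_i\le C\sum_j\kappa(x_i-x_j),\qquad \sum_{i,j}\kappa(x_i-x_j)\le C\sum_in_i,\qquad\sum_i\frac{|f(x_i)|^p}{n_i}\le\sum_Q\sup_Q|f|^p ,
\end{equation}
where the last bound holds for any function $f$.

\begin{lemma}\label{lem:CZ}
For $p\in\{2,4\}$ and every finitely supported scalar or vector measure $\nu$,
\begin{equation}\label{eq:CZ}
\sum_Q\sup_Q|\nabla^2w*\nu|^p\le C\sum_Q|\nu|(Q)^p .
\end{equation}
In particular, the following hold.
\begin{itemize}
\item[(1)] For all $x,u,v$, we have $|u\cdot K(x)v|^2\le C\sum_in_i|u_i|^2\,\sum_in_i|v_i|^2$.
\item[(2)] For $y\in\cS_N$ and $p\in\{2,4\}$, we have $|K(y)u|_p\le C|u|_p$ and $\sum_i|D_i(y)|^4\le CN$.
\item[(3)] For $y\in\cS_N$ and every $S$, we have $\|H-H^S\|_{HS}^2\le C(N|S^c|)^{1/2}$. Also $\cZ(H)\le CN$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $f=\chi_{1/2}*\nu$ and $f'=\nabla^2(g*f)$, so that $\nabla^2w*\nu=\chi_{1/2}*f'$. Since $\chi$ is bounded and compactly supported, $\|f\|_{L^p}^p\le C\sum_Q|\nu|(Q)^p$, and the left side of \eqref{eq:CZ} is at most $C\|f'\|^p_{L^p}$. The Calder\'on--Zygmund inequality $\|f'\|_{L^p}\le C\|f\|_{L^p}$ \cite[Chapter III]{Ste70} gives \eqref{eq:CZ}.

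For (1), take $\nu=\sum_jv_j\delta_{x_j}$ and use the Cauchy--Schwarz inequality. For (2), each cube contains at most one point of $y$, and we take $\nu=\sum_ju_j\delta_{y_j}$ and $\nu=\sum_j\delta_{y_j}$. For (3), separation gives $\sum_j|K_{ij}|^2\le C$. Hence $\|H-H^S\|^2_{HS}\le C\sum_{i\notin S}(1+|D_i|^2)$, and we apply (2). The bound on $\cZ(H)$ follows from the case $S=\emptyset$ and \eqref{eq:HW}.
\end{proof}

\subsection{Hessians of Near Minimizers}
The Hessian of a near minimizer can have negative eigenvalues. The next lemma shows that they contribute little on any vector with a bounded fourth moment per particle. The vector may depend on the configuration, as $U_t$ will.

\begin{lemma}\label{lem:stable}
Let $\Lambda\ge1$ and $\theta>0$. Let $y\in\cS_N$, and suppose that $|D_i(y)|\le\Lambda$ for all $i\in S$. Then, for every $u$,
\[
u\cdot(H^S)_-u\le\theta\big(N+|u|_4^4\big)+C_{\Lambda,\theta}\ex(y).
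\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:CZ}(2), $H^S$ has operator norm at most $C\Lambda$ for both $|\cdot|_2$ and $|\cdot|_4$. There is a polynomial $q$, depending only on $d$, $\Lambda$ and $\theta$, such that
\[
t_-\le\theta/2-t\,q(t)^2\qquad\text{for }|t|\le C\Lambda .
\]
To find it, uniformly approximate the piecewise linear function that equals $1$ for $t\le-\theta/4$ and $0$ for $t\ge0$. Let $v$ be the vector $q(H^S)u$ with its entries outside $S$ set to zero. Then
\[
u\cdot(H^S)_-u\le\tfrac\theta2|u|_2^2-v\cdot H^Sv,\qquad |v|_4\le C_{\Lambda,\theta}|u|_4,\qquad |u|_2^2\le\tfrac12\big(N+|u|_4^4\big).
\]
Let $v'$ be obtained from $v$ by setting to zero the entries with $|v_i|>L$. Since $|v-v'|_2\le|v|_4^2/L$,
\[
|v\cdot H^Sv-v'\cdot H^Sv'|\le C\Lambda L^{-1}|v|_2|v|_4^2\le C_{\Lambda,\theta}L^{-1}\big(N+|u|_4^4\big).
\]
For $0<s\le1/(8L)$, add the two inequalities $V(y\pm sv')\ge E_N(0)$ and use \eqref{eq:taylor}. As $v'$ vanishes outside $S$, this gives
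\[
-v'\cdot H^Sv'=-v'\cdot Hv'\le2s^{-2}\ex(y)+CsL^3N .
\]
Choose $L$ large and then $s$ small, both in terms of $\Lambda$ and $\theta$.
\end{proof}

A sample from $|\psi|^2$ need not belong to $\cS_N$. We repair it by moving a few particles. Let $N_{\rm out}(x)$ be the number of points of $x$ outside $\overline B_R$.

\begin{lemma}\label{lem:repair}
Let $\Lambda\ge1$. To each $x\in\R^{dN}$ one can assign, in a Borel way, a configuration $y\in\cS_N$ and a set $S$ with the following properties. First, $\ex(y)\le\ex(x)$, and $|D_i(y)|\le\Lambda$ for $i\in S$. Second, with $n_i=n_i(x)$ and $\beta=\sum_{i\notin S}n_i$,
\begin{equation}\label{eq:beta}
|S^c|\le\beta\le C\big(\ex(x)+N_{\rm out}(x)+N\Lambda^{-4}\big),\qquad\sum_in_i\le N+\beta .
\end{equation}
Third, for every $u$,
\begin{equation}\label{eq:replace}
\big|u\cdot\big(\nabla^2W(x)-H^S(y)\big)u\big|\le C(N+\beta)^{1/4}\beta^{1/4}\Big(\sum_in_i|u_i|^4\Big)^{1/2}.
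\end{equation}
\end{lemma}

\begin{proof}
Call $i$ bad if $x_i\notin\overline B_R$, or if $|x_i-x_j|<1/2$ for some $j\ne i$. Take the bad indices in increasing order. Move each of these particles to the lexicographically first minimizer of $W$ in that variable, with the others held at their current positions. By Lemma \ref{lem:separation} the resulting configuration $y$ belongs to $\cS_N$, and $V(y)=W(y)\le W(x)\le V(x)$.

Let $S$ consist of the indices that are not bad and satisfy $|D_i(y)|\le\Lambda$. An index that is not bad has $n_i=1$. The sum of $n_i$ over the bad indices is at most $2P(x)+N_{\rm out}(x)$. So \eqref{eq:beta} follows from \eqref{eq:pairs} and Lemma \ref{lem:CZ}(2).

To prove \eqref{eq:replace}, we treat $K$ and $D$ separately. The matrices $K(x)$ and $K(y)$ agree on $S\times S$. By Lemma \ref{lem:CZ}(1), the contribution of $K$ is therefore at most
\[
C\Big(\sum_in_i|u_i|^2\Big)^{1/2}\Big(\sum_{i\notin S}n_i|u_i|^2\Big)^{1/2}.
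\]
The Cauchy--Schwarz inequality in each factor bounds this by the right side of \eqref{eq:replace}.

The contribution of $D$ is at most
\[
\sum_ir_i|u_i|^2\le\Big(\sum_i\frac{r_i^2}{n_i}\Big)^{1/2}\Big(\sum_in_i|u_i|^4\Big)^{1/2},\qquad r_i=|(F_x-F_y)(x_i)|+1_{\{i\notin S\}}|F_y(x_i)|.
\]
Here $F_x-F_y=\nabla^2w*\nu$ with $\nu=\sum_{i\text{ bad}}(\delta_{x_i}-\delta_{y_i})$, and $\sum_Q|\nu|(Q)^2\le4\beta$. By \eqref{eq:counts} and \eqref{eq:CZ},
\[
\sum_i\frac{|(F_x-F_y)(x_i)|^2}{n_i}\le C\beta,\qquad\sum_i\frac{|F_y(x_i)|^4}{n_i}\le CN .
\]
Hence $\sum_ir_i^2/n_i\le C\beta+C(N\beta)^{1/2}\le C(N+\beta)^{1/2}\beta^{1/2}$, which proves \eqref{eq:replace}.
\end{proof}

\section{The Low Density Expansion}\label{sec:expansion}

\begin{definition}\label{def:b}
A \emph{minimizing sequence} is a family $y^N\in\cS_N$, with $N$ running through an infinite set of integers, such that $\ex(y^N)=o(N)$. We set
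\[
b=\inf\Big\{\liminf_{N\to\infty}\frac{\cZ(H(y^N))}{N}:\ (y^N)\text{ is a minimizing sequence}\Big\}.
\]
\end{definition}

Minimizing sequences exist by Lemma \ref{lem:separation}. The quantum correction to the energy per particle is
\[
G(\hbar)=\liminf_{N\to\infty}\frac{E_N(\hbar)-E_N(0)}{N}.
\]

\begin{theorem}\label{thm:main}
For every $d\ge3$,
\[
G(\hbar)=b\,\hbar+o(\hbar)\quad\text{as }\hbar\downarrow0,\qquad\text{and}\qquad\frac{\sqrt d}2\le b\le\frac d2 .
\]
\end{theorem}

\begin{corollary}\label{cor:3d}
For the three-dimensional electron gas, the expansion \eqref{eq:wigner} holds with the constant $b\in[\sqrt3/2,\,3/2]$ of Definition \ref{def:b}. Moreover, every limit point as $N\to\infty$ of the ground state kinetic energy per electron equals $\frac b2r_s^{-3/2}+o(r_s^{-3/2})$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:3d}]
The theorem combines Lemmas \ref{lem:bounds}, \ref{lem:upper} and \ref{lem:lower} below. For $d=3$, $G(\hbar)$ is a true limit by \cite{LN75}, and $r_se(r_s)=e_{\rm cl}+G(r_s^{-1/2})$. This gives \eqref{eq:wigner}.

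Let $\psi_N$ be ground states, and let $t$ be a limit point of $\frac{\hbar^2}{2N}\int|\nabla\psi_N|^2$. Using $\psi_N$ as a trial state for $E_N(\lambda\hbar)$ gives $G(\lambda\hbar)\le G(\hbar)+(\lambda^2-1)t$. Thus $(\lambda^2-1)t/\hbar\ge(\lambda-1)b+o(1)$ for each $\lambda>0$. Letting $\lambda\to1$ from both sides shows that $t/\hbar\to b/2$.
\end{proof}

The bounds on $b$ come from the harmonicity of $g$. For a lattice, the trace identity in the next proof is known as the Kohn sum rule.

\begin{lemma}\label{lem:bounds}
We have $\sqrt d/2\le b\le d/2$.
\end{lemma}

\begin{proof}
Consider a minimizing sequence and let $S=\{i:|D_i|\le\Lambda\}$, so that $|S^c|\le CN\Lambda^{-4}$. Average Lemma \ref{lem:stable} over a standard Gaussian vector $u$. Together with \eqref{eq:HW} and Lemma \ref{lem:CZ}(3), this gives $\Tr H_-\le C(\theta+\Lambda^{-1})N+o(N)$. Since $\theta$ and $\Lambda$ are arbitrary, $\Tr H_-=o(N)$.

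By \eqref{eq:hessian}, each block $H_{ij}$ is symmetric with trace $d\,\delta_{ij}$. So $\Tr H=dN$, and
\[
\cZ(H)\le\tfrac12(dN\Tr H_+)^{1/2}=\tfrac12dN+o(N).
\]
For the lower bound, let $J$ range over the matrices $e_\alpha e_\gamma^T-e_\gamma e_\alpha^T$ with $1\le\alpha<\gamma\le d$, where $(e_\alpha)$ is the standard basis of $\R^d$. Every symmetric $d\times d$ matrix $A$ satisfies $\sum_JJ^TAJ=(\Tr A)\Id-A$. Let $J$ act on all particles at once, and apply this identity to each block:
\[
H-d\Id=-\sum_JJ^THJ\le\sum_JJ^TH_-J .
\]
The right side is positive semidefinite with trace $(d-1)\Tr H_-$. Hence $\Tr(H-d\Id)_+=o(N)$. Since $\sqrt{t_+}\ge\big(t-(t-d)_+\big)/\sqrt d$ for all real $t$, we get $\cZ(H)\ge\frac12\sqrt d\,N-o(N)$.
\end{proof}

For the upper bound we use the Gaussian ground state of the harmonic problem, compressed so that no particle can leave a small ball.

\begin{lemma}\label{lem:upper}
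We have $\limsup_{\hbar\downarrow0}G(\hbar)/\hbar\le b$.
\end{lemma}

\begin{proof}
Let $y=y^N$ be a minimizing sequence, and let $\theta,\hbar\in(0,1)$. Put $\Omega=(H_++\theta\Id)^{1/2}$. Then
\begin{equation}\label{eq:omega}
\Tr\Omega\le2\cZ(H)+dN\sqrt\theta\le CN .
\end{equation}
Let $\xi\sim\mathcal N(0,\frac\hbar2\Omega^{-1})$. Each of its $dN$ scalar coordinates $\xi_\alpha$ has variance at most $\hbar/\sqrt\theta$. Its score $\zeta=-\frac2\hbar\Omega\xi$ has covariance $\frac2\hbar\Omega$. With $a=1/(32\sqrt d)$, define
\[
u_\alpha=a\arctan(\xi_\alpha/a).
\]
Then $\E u=0$, and $|u_i|\le\pi/64<1/16$ for each particle $i$. The density $p$ of $u$ vanishes to infinite order at the boundary of its support, and $\sqrt p\in C_c^\infty(\R^{dN})$.

To keep the particles inside $B_R$, set $v_i=-y_i/(16|y_i|)$ if $|y_i|>R-1/16$, and $v_i=0$ otherwise. By separation, only $o(N)$ of the $v_i$ are nonzero. Let $\psi(x)=\sqrt{p(x-y-v)}$. This function is supported in $B_R^N$, and it confines particle $i$ to within $1/8$ of $y_i$. Its images under permutations of the particles have disjoint supports. Antisymmetrizing it, with all spins equal, therefore does not change its energy, and $E_N(\hbar)\le\cE_\hbar(\psi)$.

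\noindent\textbf{Step 1: Kinetic energy.} By the change of variables formula,
\[
\partial_\alpha\log p(u)=\zeta_\alpha+a^{-2}\big(\xi_\alpha^2\zeta_\alpha+2\xi_\alpha\big).
\]
By Gaussian moment bounds, the second term has mean square at most $C_\theta\hbar(1+\Omega_{\alpha\alpha})$. Using \eqref{eq:omega} and the triangle inequality in $L^2$,
\[
\frac{\hbar^2}{2}\int|\nabla\psi|^2=\frac{\hbar^2}8I(p)\le\frac\hbar4\Tr\Omega+C_\theta\hbar^2N .
\]

\noindent\textbf{Step 2: Potential energy.} Lemma \ref{lem:CZ}(2) gives $v\cdot Hv=o(N)$. The inequality $V(y-v)\ge E_N(0)$ and \eqref{eq:taylor} then give $\nabla V(y)\cdot v\le o(N)$. Apply \eqref{eq:taylor} to the displacement $v+u$ and use $\E u=0$:
\[
\E V(y+v+u)\le E_N(0)+\tfrac12\E[u\cdot Hu]+C_\theta\hbar^{3/2}N+o(N).
\]
Since $|u_\alpha-\xi_\alpha|\le C|\xi_\alpha|^3$, Lemma \ref{lem:CZ}(2) shows that $\E[u\cdot Hu]\le\E[\xi\cdot H\xi]+C_\theta\hbar^2N$. Since $H\le\Omega^2$, we have $\E[\xi\cdot H\xi]\le\frac\hbar2\Tr\Omega$.

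Add the two steps, use \eqref{eq:omega}, and take the infimum over minimizing sequences. This yields $G(\hbar)\le\hbar\big(b+\frac d2\sqrt\theta\big)+C_\theta\hbar^{3/2}$. Let $\hbar\downarrow0$ and then $\theta\downarrow0$.
\end{proof}

\begin{lemma}\label{lem:lower}
We have $\liminf_{\hbar\downarrow0}G(\hbar)/\hbar\ge b$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,b)$. There are $\delta'>0$ and $N_0$ such that
\begin{equation}\label{eq:uniformb}
\cZ(H(y))\ge(b-\delta)N\qquad\text{whenever }N\ge N_0,\ y\in\cS_N,\ \ex(y)\le\delta'N .
\end{equation}
Otherwise we could build a minimizing sequence that contradicts Definition \ref{def:b}. Fix also $T,\Lambda\ge1$ and $\theta>0$. Let $\hbar$ be so small that $\eps=T\hbar\le1$, and put $\eta=\hbar+\Lambda^{-4}$.

Let $N\ge N_0$ and let $\psi$ be any normalized wave function. Since $b\le d/2$, we may assume that $\cE_\hbar(\psi)\le E_N(0)+d\hbar N$.

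\noindent\textbf{Step 1: The diffusion.} Let $\rho=|\psi|^2*\mathcal N(0,\tau\Id)$. Convolution decreases Fisher information, so $I(\rho)\le4\int|\nabla\psi|^2$. As $g$ is superharmonic, $\E_\rho V\le\int V|\psi|^2+\tau dN/2$. Choose $\tau$ so small that
\begin{equation}\label{eq:smooth}
\frac{\hbar^2}8I(\rho)+\E_\rho V\le\cE_\hbar(\psi)+\hbar^2N,\qquad\E_\rho N_{\rm out}\le\hbar N .
\end{equation}
Then $\E_\rho\ex\le C\hbar N$. Run the diffusion \eqref{eq:langevin}, and let $y$, $S$ and $\beta$ be assigned to $X_0$ by Lemma \ref{lem:repair}. By \eqref{eq:beta}, \eqref{eq:counts} and Lemma \ref{lem:pair}, for every $t\le\eps$,
\begin{equation}\label{eq:moments}
\E\beta\le C\eta N,\qquad\E_\rho\sum_{i,j}\kappa(x_i-x_j)\le CN,\qquad\E\sum_in_i(X_0)|U_{i,t}|^4\le C\eps^2N .
\end{equation}

\noindent\textbf{Step 2: The quadratic form.} Let $A(X_0)=(H^S(y))_+$, which has norm at most $C\Lambda$. By \eqref{eq:replace}, H\"older's inequality and \eqref{eq:moments},
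\[
\E\big|U_t\cdot\big(\nabla^2W(X_0)-H^S(y)\big)U_t\big|\le C\eps N\eta^{1/4}.
\]
Lemma \ref{lem:stable}, applied to $u=U_t/\sqrt\eps$, gives
\[
\E\big[U_t\cdot(H^S(y))_-U_t\big]\le\eps N\big(C\theta+C_{\Lambda,\theta}\hbar\big).
\]
Therefore
\[
\E\big\langle U\cdot(\nabla^2W-A)(X_0)\,U\big\rangle\ge-C\eps N\big(\eta^{1/4}+\theta+C_{\Lambda,\theta}\hbar\big).
\]

\noindent\textbf{Step 3: The zero-point energy.} By Markov's inequality, $\ex(y)\le\delta'N$ with probability at least $1-C\hbar/\delta'$. By \eqref{eq:HW} and Lemma \ref{lem:CZ}(3), $\cZ(A)=\cZ(H^S(y))\ge\cZ(H(y))-CN^{7/8}\beta^{1/8}$. So \eqref{eq:uniformb} and \eqref{eq:moments} give
\[
\E_\rho\cZ(A)\ge N\big(b-\delta-C\hbar/\delta'-C\eta^{1/8}\big).
\]

Now apply Theorem \ref{thm:langevin}, recalling that $W\le V$ and $\inf W=E_N(0)$. With \eqref{eq:smooth} and the estimates above,
\[
\frac{\cE_\hbar(\psi)-E_N(0)}{\hbar N}\ge b-\delta-C\Big(\frac1{\sqrt T}+\frac{\hbar}{\delta'}+\eta^{1/8}\Big)-CT\Big(\sqrt{T\hbar}+\eta^{1/4}+\theta+C_{\Lambda,\theta}\hbar\Big).
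\]
The right side depends neither on $\psi$ nor on $N\ge N_0$, so it is a lower bound for $G(\hbar)/\hbar$. Let $\hbar\downarrow0$, then $\theta\downarrow0$ and $\Lambda\to\infty$, then $T\to\infty$, and finally $\delta\downarrow0$.
\end{proof}

\section{Examples}\label{sec:examples}

We now evaluate $b$ when the classical gas is a crystal, and then show that it is one in dimensions $8$ and $24$.

Let $\mathcal Y$ be the space of subsets of $\R^d$ that contain the origin and have all distances at least $1/2$. It is compact for the vague convergence of counting measures. For $y\in\cS_N$, let $\mathbf P_N$ be the law on $\mathcal Y$ of the set $\{y_j-y_i:1\le j\le N\}$, where the index $i$ is chosen uniformly. Put $\nu_N=\sum_i\delta_{y_i}-\rho_01_{B_R}$. Only $o(N)$ points lie within a bounded distance of $\partial B_R$. Hence, for every even Schwartz function $f$,
\begin{equation}\label{eq:neutral}
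\iint f(z-z')\,\nu_N(dz)\,\nu_N(dz')=\sum_{i,j}f(y_i-y_j)-N\rho_0\int f+o(N).
\end{equation}

\subsection{Zero-point energy of a lattice}
Let $\LL$ be a lattice of density $\rho_0$ whose group of orthogonal symmetries acts irreducibly on $\R^d$. The bcc, $E_8$ and Leech lattices have this property. The dynamical matrix of $\LL$ and its phonon zero-point energy are
\[
\cD(k)=\Id-\sum_{\ell\in\LL\setminus\{0\}}\nabla^2g(\ell)\cos(k\cdot\ell),\qquad b(\LL)=\frac1{|\mathrm{BZ}|}\int_{\mathrm{BZ}}\cZ(\cD(k))\,dk .
\]
Here $\mathrm{BZ}$ is the Brillouin zone, and the series converges in $L^2(\mathrm{BZ})$. For the bcc lattice, $b(\LL)$ is the number computed in \cite{CM60,Car61}. We say that a sequence $y^N\in\cS_N$ \textbf{crystallizes} on $\LL$ if every limit point of $\mathbf P_N$ is concentrated on orthogonal images of $\LL$. This allows grains of different orientations and a vanishing density of defects.

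\begin{theorem}\label{thm:lattice}
If $(y^N)$ crystallizes on $\LL$, then $\cZ(H(y^N))/N\to b(\LL)$. In particular, $b=b(\LL)$ if every minimizing sequence crystallizes on $\LL$.
\end{theorem}

\begin{proof}
\noindent\textbf{Step 1.} We show that $\sum_i|H_{ii}-\Id|^2=o(N)$. Fix $L\ge1$. By Lemma \ref{lem:CZ}(2), the indices with $|y_i|\ge R-L$ contribute $o(N)$. For the others, Newton's theorem gives
\[
H_{ii}=\sum_{j\ne i}\nabla^2(g-w_L)(y_i-y_j)-\nabla^2w_L(0)+(\nabla^2w_L*\nu_N)(y_i).
\]
The first term is a continuous function on $\mathcal Y$. By irreducibility it equals $s_L\Id$ on each orthogonal image of $\LL$, for some scalar $s_L$. Taking traces gives $s_L=\rho_0^{-1}\sum_{\ell\ne0}\sigma_L(\ell)$, which tends to $1$ as $L\to\infty$. The second term is $O(L^{-d})$.

The third term is $(\chi_L*f)(y_i)$ with $f=\nabla^2(g*\chi_L*\nu_N)$. Separation gives $\sum_i\chi_L(y_i-z)\le C$ for all $z$. By Jensen's inequality, Plancherel's theorem and \eqref{eq:neutral},
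\[
\sum_i|(\chi_L*f)(y_i)|^2\le C\|f\|_{L^2}^2\le C\|\chi_L*\nu_N\|_{L^2}^2=CN\Big(\sum_{\ell\in\LL}\sigma_L(\ell)-\rho_0\Big)+o(N).
\]
The bracket tends to zero as $L\to\infty$, which proves the claim.

\noindent\textbf{Step 2.} Let $\phi:\R^d\to[0,1]$ be continuous, radial and compactly supported, with $\phi=1$ on $B_1$. Let $H^{(r)}$ have diagonal blocks $\Id$ and off-diagonal blocks $\phi((y_i-y_j)/r)H_{ij}$. Define $\cD^{(r)}$ by inserting the same cutoff in $\cD$. By Step 1 and separation, $\|H-H^{(r)}\|_{HS}^2\le Cr^{-d}N+o(N)$.

For fixed $r$ the matrices $H^{(r)}$ are uniformly bounded. For each integer $m\ge1$, the quantity $N^{-1}\Tr(H^{(r)})^m$ is the $\mathbf P_N$-mean of a continuous, orthogonally invariant function on $\mathcal Y$. It therefore converges to the value of that function at $\LL$, which is the average of $\Tr\cD^{(r)}(k)^m$ over $\mathrm{BZ}$. By polynomial approximation, $\cZ(H^{(r)})/N$ converges to the average of $\cZ(\cD^{(r)}(k))$. Let $r\to\infty$ and use \eqref{eq:HW} on both sides.
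\end{proof}

\subsection{Dimensions 8 and 24}
Let $\LL$ be the $E_8$ lattice if $d=8$ and the Leech lattice if $d=24$, scaled to density $\rho_0$. Let $p_t(z)=(4\pi t)^{-d/2}e^{-|z|^2/4t}$. In their proof of universal optimality, Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV22} construct, for each $t>0$, a radial Schwartz function $f_t$ such that
\begin{equation}\label{eq:LP}
f_t\le p_t\ \text{ on }\R^d\setminus\{0\},\qquad\widehat{f_t}\ge0,\qquad\rho_0\int f_t-f_t(0)=\sum_{\ell\in\LL\setminus\{0\}}p_t(\ell).
\end{equation}
Petrache and Serfaty \cite{PS20} deduced that $\LL$ minimizes the classical Coulomb energy, by writing $g$ as a mixture of Gaussians. We combine their approach with the uniqueness argument of Cohn and Elkies \cite{CE03}.

\begin{theorem}\label{thm:e8}
For $d\in\{8,24\}$, every minimizing sequence crystallizes on $\LL$. Hence $G(\hbar)=b(\LL)\,\hbar+o(\hbar)$.
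\end{theorem}

\begin{proof}
We have $g=c\int_0^\infty p_t\,dt$ with $c=d|B_1|$. For a finite set $A$ and a region $O$ with $\rho_0|O|=\#A$, put
\[
\Gamma_t(A,O)=\sum_{\substack{a,a'\in A\\ a\ne a'}}p_t(a-a')-2\rho_0\sum_{a\in A}\int_Op_t(a-z)\,dz+\rho_0^2\iint_{O^2}p_t(z-z')\,dz\,dz' .
\]
The jellium energy of $A$ with background on $O$ is $\frac c2\int_0^\infty\Gamma_t\,dt$. Dropping the positive terms, or using that $p_t$ is positive definite, gives
\begin{equation}\label{eq:minorant}
\Gamma_t(A,O)\ge-\#A\,\min\{2\rho_0,\,p_t(0)\},
\end{equation}
and this minorant is integrable in $t$. Set $\gamma(t)=\sum_{\ell\ne0}p_t(\ell)-\rho_0$.

\noindent\textbf{Step 1.} We show that $\gamma$ is integrable and that $\limsup_N E_N(0)/N\le\frac c2\int_0^\infty\gamma$. Let $\Pi$ be a fundamental parallelepiped of $\LL$ centered at the origin. Take $A=\{\ell\in\LL:\ell+\Pi\subset B_R\}$ and $O=A+\Pi$, so that $\#A=N-o(N)$. Place the remaining points independently and uniformly in $B_R\setminus O$. On average, these points and their background have no interaction with $(A,O)$, and their own energy is nonpositive. Thus $E_N(0)\le\frac c2\int_0^\infty\Gamma_t(A,O)\,dt$.

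For each $t$ we have $\Gamma_t(A,O)/N\to\gamma(t)$, and $\Gamma_t\le CN$ for $t\le1$. For $t\ge1$, each cell is neutral and has no dipole moment, so Taylor's formula gives $|p_{t/2}*(\delta_0-\rho_01_\Pi)|\le Ct^{-1}p_t$. The function $p_{t/2}*(\sum_{a\in A}\delta_a-\rho_01_O)$ thus has supremum norm at most $C/t$ and $L^1$ norm at most $CN/t$. Its squared $L^2$ norm dominates $\Gamma_t$, so $\Gamma_t\le CN/t^2$. Together with \eqref{eq:minorant}, this justifies dominated convergence.

\noindent\textbf{Step 2.} Take a minimizing sequence, and pass to a subsequence along which $\mathbf P_N\to\mathbf P$. Let $Y$ have law $\mathbf P$. By \eqref{eq:neutral},
\[
\frac{\Gamma_t(y^N,B_R)}{N}\to\tilde\gamma(t):=\E\sum_{z\in Y\setminus\{0\}}p_t(z)-\rho_0 .
\]
For $f=f_t$ the left side of \eqref{eq:neutral} is nonnegative. With \eqref{eq:LP}, this gives $\tilde\gamma\ge\gamma$. On the other hand, Fatou's lemma, \eqref{eq:minorant} and Step 1 give $\int\tilde\gamma\le\int\gamma$. Both functions are continuous, so they are equal. By uniqueness of Laplace transforms,
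\begin{equation}\label{eq:distances}
\E\sum_{z\in Y}\delta_{|z|}=\sum_{\ell\in\LL}\delta_{|\ell|}.
\end{equation}
Let $\phi\in C_c([0,\infty))$ be nonnegative and vanish at the lengths of the vectors of $\LL$. Then \eqref{eq:distances} shows that $\sum_{j,l}\phi(|y_j-y_l|)=o(N)$. Each pair of points lies within a fixed distance of only boundedly many $y_i$. It follows that, almost surely, the distance between any two points of $Y$ is the length of a vector of $\LL$.

\noindent\textbf{Step 3.} Rescale so that $\LL$ is even and unimodular. All squared distances in $Y$ are then even integers. Since $0\in Y$, polarization shows that $Y$ generates an even integral lattice $\LL_Y$. If $\LL_Y$ has full rank, its covolume is the square root of a positive integer. So the upper density $\limsup_{r\to\infty}\#(Y\cap B_r)/|B_r|$ is at most $1$, with equality only if $\LL_Y$ is unimodular of rank $d$.

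For $r\ge1$ these ratios are uniformly bounded, and their means tend to $1$ by \eqref{eq:distances}. By Fatou's lemma, the upper density is $1$ almost surely. Then every $v\in\LL_Y$ is a difference of two points of $Y$. Indeed, if $Y$ and $Y+v$ were disjoint, the upper density would be at most $1/2$. In dimension $24$ this shows that $\LL_Y$ has no vector of squared length $2$.

Up to isometry, $E_8$ is the only even unimodular lattice of rank $8$, and the Leech lattice is the only one of rank $24$ without such vectors \cite{CS99}. So $\LL_Y$ is an orthogonal image of $\LL$. Finally, $Y\subset\LL_Y$ and \eqref{eq:distances} force $Y=\LL_Y$ almost surely. The last assertion follows from Theorems \ref{thm:main} and \ref{thm:lattice}.
\end{proof}

\section*{Notations}

\begin{center}
\begin{tabular}{cl}
\hline
\textbf{Symbol} & \textbf{Meaning}\\
\hline
$g$, $w_a$ & Coulomb potential and its smoothing at scale $a$\\
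$V$, $W$ & Jellium energy and its smoothed version\\
$E_N(\hbar)$, $E_N(0)$ & Quantum and classical ground state energies\\
$\ex(x)$ & Excess energy $V(x)-E_N(0)$\\
$\cS_N$ & Configurations in $\overline B_R$ with all distances at least $1/2$\\
$H$, $H^S$ & Hessian of $V$ and its restriction to the particles in $S$\\
$\cZ(A)$ & Zero-point energy $\frac12\Tr\sqrt{A_+}$\\
$X_t$, $\bar X$, $U_t$ & Langevin diffusion, its time average, and their difference\\
$n_i$ & Number of particles in the grid cube of particle $i$\\
$G(\hbar)$ & Quantum correction to the energy per particle\\
\hline
\end{tabular}
\end{center}

\end{document}
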